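\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\n}{\mathbf{n}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\rr}{\mathbf{r}}

\title[Equal sums of three squares and three biquadrates]{An asymptotic formula for the non-diagonal solutions of simultaneous quadratic and biquadratic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11D45, 11D72, 14G05}

\begin{document}

\begin{abstract}
We prove an asymptotic formula with a power saving for the number of non-diagonal pairs of triples of positive integers up to $B$ which have the same sum of squares and the same sum of fourth powers. This number was only known to lie between constant multiples of $B^2\log B$ and $B^{5/2+\varepsilon}$, and we show that it is asymptotic to $81\pi^{-2}\log(4/3)B^2\log B$.
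\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Given integers $1\leq k<n$, consider the system
\[
x_1^k+x_2^k+x_3^k=y_1^k+y_2^k+y_3^k,\qquad x_1^n+x_2^n+x_3^n=y_1^n+y_2^n+y_3^n .
\]
A solution is diagonal if $\x$ is a permutation of $\y$. There are $6B^3+O(B^2)$ diagonal solutions in positive integers up to $B$, and we write $N_{k,n}(B)$ for the number of non-diagonal ones. The paucity problem asks for a proof that $N_{k,n}(B)=o(B^3)$ when $n\geq 3$ and, in its precise form, for the true size of $N_{k,n}(B)$.

Let us recall what is known. For $(k,n)=(1,2)$ the order of magnitude is $B^3\log B$, see \cite{BB10}. For $(k,n)=(1,3)$, Vaughan and Wooley \cite{VW95} showed that it is $B^2(\log B)^5$. This system defines the Segre cubic, for which la Bret\`eche \cite{Bre07} proved Manin's conjecture. As far as we know, the order of magnitude has not been found for any other pair. Bounds of the shape $B^{3-\delta}$ were obtained by Greaves \cite{Gre97} with a sieve, and by Wooley \cite{Woo96}, Skinner and Wooley \cite{SW97} and Tsui and Wooley \cite{TW99} with slicing arguments. Using the determinant method, Salberger \cite{Sal07} then proved that $N_{k,n}(B)\ll B^{5/2+\varepsilon}$ whenever $kn\geq 6$ and $n\geq 4$.

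The purpose of this article is to settle the case $(k,n)=(2,4)$, that is
\begin{equation}\label{system}
\begin{aligned}
x_1^2+x_2^2+x_3^2&=y_1^2+y_2^2+y_3^2,\\
x_1^4+x_2^4+x_3^4&=y_1^4+y_2^4+y_3^4 .
\end{aligned}
\end{equation}
Its non-diagonal solutions are the symmetric ideal solutions of degree five of the Prouhet--Tarry--Escott problem. Tsui and Wooley \cite{TW99} proved that
\[
B^2\log B\ll N_{2,4}(B)\ll B^{36/13+\varepsilon},
\]
and Salberger's exponent $5/2$ is the best that we have found in the literature.

The equations \eqref{system} define a threefold $V\subset\mathbb{P}^5$ with trivial canonical class. Let $W$ be the group of the $48$ signed permutation matrices of size three. We call a solution \emph{trivial} if $\x=w\y$ for some $w\in W$, and \emph{special} if $x_1\pm x_2\pm x_3=0$ for some choice of signs. The identity
\begin{equation}\label{heron}
\prod_{\pm,\pm}(x_1\pm x_2\pm x_3)=2(x_1^4+x_2^4+x_3^4)-(x_1^2+x_2^2+x_3^2)^2
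\end{equation}
shows that $\y$ then satisfies a relation of the same kind. The trivial solutions form $48$ planes in $V$ and the special ones form $16$ quadric surfaces. All other solutions are called \emph{sporadic}. We prove the two following results.

\begin{theorem}\label{main}
There is a real constant $c$ such that, for any fixed $\varepsilon>0$ and all $B\geq 2$,
\[
N_{2,4}(B)=\frac{81\log(4/3)}{\pi^2}B^2\log B+cB^2+O\left(B^{16/9+\varepsilon}\right).
\]
\end{theorem}

\begin{theorem}\label{sporadic}
For any fixed $\varepsilon>0$, the system \eqref{system} has $O(B^{16/9+\varepsilon})$ sporadic solutions in integers of absolute value at most $B$.
\end{theorem}

By orthogonality, theorem \ref{main} gives the first three terms in the asymptotic expansion of the sixth moment of $\sum_{x\leq B}e^{2\pi i(\alpha x^4+\beta x^2)}$. By \eqref{heron} and Heron's formula, theorem \ref{sporadic} bounds the number of pairs of non-congruent integer triangles with the same area and the same sum of squared sides. Since $16/9<2$, it also shows that every line of $V$ defined over $\QQ$ lies in one of the $48$ planes or $16$ quadrics.

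The main task is theorem \ref{sporadic}. Projection from any of the $48$ planes fibres $V$ in plane cubics over $\mathbb{P}^2$. We show that every non-trivial solution has, under one of these projections, an image which is of small height or which is congruent to nine fixed points to large moduli. These nine congruences are then merged into a single one on a short line through the image, and the points in each fibre are bounded by a theorem of Heath-Brown \cite{HB02}.

Three of the ingredients have precedents. The factorization of the differences $x_i\pm y_j$ is in the spirit of Vaughan and Wooley \cite{VW95,VW97}. Selecting one of several fibrations through an inequality between heights goes back to work of Heath-Brown \cite{HB97} and of Salberger on del Pezzo surfaces, see \cite[Section 3.1]{BS14}. Merging congruences before counting is a standard device on torsors with several equations, see for instance \cite[Section 5.1]{LB12}. The essential new input is the second inequality of lemma \ref{heights}.

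Section \ref{prelim} collects some counting estimates. Section \ref{fibrations} describes the fibrations and proves the inequalities between heights, and section \ref{main term} counts the special solutions. The two theorems are proved in section \ref{proof}.

\section{Counting estimates}\label{prelim}

Implied constants may depend on $\varepsilon$, whose value may change from line to line. For a real vector $\mathbf{a}$ we let $|\mathbf{a}|$ be the largest absolute value of its coordinates. If $\mathbf{a}$ is integral and non-zero, its height is $H(\mathbf{a})=|\mathbf{a}|/\gcd(\mathbf{a})$. For a primitive $\mathbf{a}\in\ZZ^3$, we write $\mathbf{a}^{\perp}$ for the lattice of integer vectors orthogonal to $\mathbf{a}$. Its determinant is the Euclidean length of $\mathbf{a}$.

\begin{lemma}\label{directions}
Let $\Lambda$ be a lattice in a Euclidean plane and let $\mathcal{K}$ be a convex subset of this plane, symmetric about the origin and of area $\mathcal{A}$. Any set of non-zero and pairwise non-proportional points of $\Lambda\cap\mathcal{K}$ has at most $1+\mathcal{A}/\det\Lambda$ elements.
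\end{lemma}

\begin{proof}
Given $N\geq 2$ such points, order them and their opposites by argument. Together with the origin, consecutive points span $2N$ triangles in $\mathcal{K}$ with disjoint interiors, each of area at least $\det\Lambda/2$.
\end{proof}

Let $\omega=e^{2\pi i/3}$ and let $\mathcal{E}=\ZZ[\omega]\setminus\{0\}$. We denote by $\vol$, or by $\D z$, the measure on $\mathbb{C}$ for which $\ZZ[\omega]$ has covolume $1$. It is $2/\sqrt3$ times the Lebesgue measure. Let $\mathcal{G}$ be the set of $\gamma\in\mathcal{E}$ coprime to $\bar\gamma$ and put $\kappa=9/(2\pi^2)$.

\begin{lemma}\label{eisenstein}
Let $U\geq1$ and let $\mathcal{K}$ be a convex subset of the disc $|z|\leq U$. Then
\[
\#(\mathcal{E}\cap\mathcal{K})=\vol\mathcal{K}+O(U),\qquad
\#(\mathcal{G}\cap\mathcal{K})=\kappa\vol\mathcal{K}+O(U\log 2U).
\]
\end{lemma}

\begin{proof}
The first estimate is classical. An element of $\mathcal{E}$ lies in $\mathcal{G}$ exactly when it is divisible neither by $\sqrt{-3}$ nor by a rational prime. M\"obius inversion therefore gives
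\[
\#(\mathcal{G}\cap\mathcal{K})=\sum_{d\leq U,\ 3\nmid d}\mu(d)\left(\frac{2\vol\mathcal{K}}{3d^2}+O\left(\frac Ud\right)\right),
\]
and $\frac23\cdot\frac98\cdot\frac6{\pi^2}=\kappa$.
\end{proof}

\begin{lemma}\label{cubics}
Let $F\in\ZZ[u_1,u_2,u_3]$ be a non-singular cubic form and let $B_1,B_2,B_3\geq1$. Uniformly in $F$, there are $O((B_1B_2B_3)^{2/9+\varepsilon})$ primitive zeros of $F$ with $|u_i|\leq B_i$.
\end{lemma}

\begin{proof}
Put $\Pi=B_1B_2B_3$ and let $\Theta$ be the largest value at $(B_1,B_2,B_3)$ of a monomial occurring in $F$. For an irreducible form of degree $d$, \cite[Theorem 3]{HB02} gives the uniform bound $O(\Theta^{-1/d^2}\Pi^{1/d+\varepsilon})$. Assume that $B_1\geq B_2\geq B_3$. As $(1:0:0)$ is not a singular point, some $u_1^2u_j$ occurs in $F$, so $\Theta\geq B_1^2B_3\geq\Pi$.
\end{proof}

The last estimate is due to Salberger. A proof is given in \cite[Theorem 1.1]{BS14}.

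\begin{lemma}\label{dP4}
Let $X\subset\mathbb{P}^4$ be a smooth quartic del Pezzo surface over $\QQ$ containing a smooth conic defined over $\QQ$. Then $X$ has $O_X(B^{1+\varepsilon})$ rational points of height at most $B$ outside its $16$ lines.
\end{lemma}

\section{The forty-eight fibrations}\label{fibrations}

Let $(\x,\y)$ be a solution of \eqref{system} in a field of characteristic zero and set
\[
K=(x_1x_2x_3)^2-(y_1y_2y_3)^2 .
\]
The equations \eqref{system} say that $\prod_j(t-y_j^2)-\prod_i(t-x_i^2)$ is the constant polynomial $K$. Hence $K=0$ if and only if the solution is trivial. Substituting $t=x_i^2$ and $t=y_j^2$, we get
\begin{equation}\label{rows}
K=\prod_{j'=1}^3(x_i^2-y_{j'}^2)=\prod_{i'=1}^3(x_{i'}^2-y_j^2)\qquad(1\leq i,j\leq3).
\end{equation}
For $w\in W$, the projection from the plane $\x=w\y$ is given by
\[
\h_w=\x-w\y .
\]
By \eqref{rows}, no coordinate of $\h_w$ vanishes at a non-trivial solution.

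Let $R$ be the set of the nine vectors $\e_i$ and $\e_i\pm\e_j$ ($i<j$), which we call roots, and let $s_{\rr}\in W$ be the reflection attached to $\rr\in R$. The group $W$ permutes the roots up to sign. We say that $w$ and $s_{\rr}w$ are neighbours. Since $\h_w-\h_{s_{\rr}w}$ is proportional to $\rr$, we have the equality of cross products
\begin{equation}\label{cross}
\h_w\times\rr=\h_{s_{\rr}w}\times\rr .
\end{equation}
Finally, we define
\[
\Delta(\h)=h_1h_2h_3\prod_{i<j}(h_i^2-h_j^2)\prod_{\pm,\pm}(h_1\pm h_2\pm h_3).
\]
Among the $13$ planes making up $\Delta=0$, three contain four roots, six contain two roots and four contain three roots. This accounts for $18+6+12=36$ pairs of roots, so $\Delta$ vanishes on every plane spanned by two roots.

We first describe the fibres. If $\x-\y=\ell\h$ with $\ell\neq0$ and if $\m=\x+\y$, then \eqref{system} becomes
\begin{equation}\label{fibre}
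\h\cdot\m=0,\qquad \sum_{i=1}^3h_im_i^3+\ell^2\sum_{i=1}^3h_i^3m_i=0 .
\end{equation}

\begin{lemma}\label{smooth}
If $\Delta(\h)\neq0$, then \eqref{fibre} defines a non-singular plane cubic in the variables $(\m:\ell)$.
\end{lemma}

\begin{proof}
Write the second equation as $C(\m)+\ell^2L(\m)=0$. The vector $\m_0=\h\times(h_1^3,h_2^3,h_3^3)$ is non-zero, so $L$ does not vanish identically on the plane $\h\cdot\m=0$, and its kernel there is spanned by $\m_0$. With $a_i=h_i^2$, we have
\[
C(\m_0)=h_1h_2h_3\sum_{\text{cyclic}}a_2a_3(a_3-a_2)^3=-\Delta(\h).
\]
Indeed, the cyclic sum is alternating, so it is $(a_2-a_1)(a_3-a_1)(a_3-a_2)$ times a symmetric quadratic form. Setting $a_1=0$ shows that this form is $2\sum a_i^2-(\sum a_i)^2$, and we apply \eqref{heron}.

At a singular point with $\ell\neq0$, the derivative in $\ell$ gives $L(\m)=0$. Then $C(\m)=0$, and so $\m=\mathbf{0}$. The derivative in $\m$ is now $\ell^2L\neq0$, a contradiction. At a singular point with $\ell=0$, the vector $(h_im_i^2)_i$ is proportional to $\h$. Thus $m_1^2=m_2^2=m_3^2\neq0$, and $\h\cdot\m=0$ gives $h_1\pm h_2\pm h_3=0$, which is excluded.
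\end{proof}

The next two lemmas are local. In both of them, $v$ is a valuation with value group $\ZZ$ on a field containing $\QQ$, and $v$ is trivial on $\QQ$. The valuation of a vector is the least valuation of its coordinates, and a bar denotes reduction to the residue field, which has characteristic zero. We consider a non-trivial solution with $v(\x,\y)=0$ and we put $\mu_w=v(\h_w)\geq0$.

\begin{lemma}\label{decomposition}
Suppose that $\bar\x=\bar\y$ and that, if this vector has two zero coordinates, they are the last two. There are integers $\lambda_w\geq0$, for $w\in W$, such that
\begin{equation}\label{lambda}
\sum_{w\in W}\lambda_w=v(K),\qquad\lambda_w\leq\mu_w,
\end{equation}
and such that, for all $w\in W$ and $\rr\in R$,
\begin{equation}\label{pair}
v(\h_w\times\rr)\geq\lambda_w+\lambda_{s_{\rr}w}.
\end{equation}
\end{lemma}

\begin{proof}
Let $W_0$ be the stabilizer in $W$ of the non-zero vector $\bar\x$, so that $\mu_w>0$ if and only if $w\in W_0$.

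Consider the bipartite multigraph on two copies of $\{1,2,3\}$ in which, for each sign $\sigma$, the vertices $i$ and $j$ are joined by $v(x_i-\sigma y_j)$ edges labelled $\sigma$. By \eqref{rows}, it is regular of degree $v(K)$. A perfect matching determines an element $w\in W$, with $w_{ij}=\sigma$ when the matching joins $i$ to $j$ by an edge labelled $\sigma$. By K\"onig's theorem, the edges of a regular bipartite multigraph can be partitioned into perfect matchings. Given such a partition, let $\lambda_w$ be the number of matchings of type $w$. Then
\begin{equation}\label{edges}
v(x_i-\sigma y_j)=\sum_{w:\ w_{ij}=\sigma}\lambda_w,
\end{equation}
and \eqref{lambda} follows.

If $\bar\x$ has at most one zero coordinate, we take any partition and we put $\nu=0$. Otherwise we put $\nu=v(x_2,x_3,y_2,y_3)>0$. In this case $W_0$ is dihedral of order $8$, and we let $G\subset W_0$ be its subgroup of four rotations. Between them, the elements of $G$ use each of the eight types of edges with $i,j\in\{2,3\}$ once, and they use the type $(1,1,+)$ four times. The eight former types have multiplicity at least $\nu$, and \eqref{rows} gives $v(x_1-y_1)=v(K)\geq4\nu$. We may therefore remove $\nu$ matchings of each type $w\in G$ before partitioning the remaining edges. This gives
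\[
\lambda_w=\nu\mathbf{1}_G(w)+\lambda_w',\qquad\lambda'_w\geq0 .
\]

We turn to \eqref{pair} and write $w'=s_{\rr}w$. By \eqref{cross}, its left-hand side is at least $\max(\mu_w,\mu_{w'})$. We may thus assume that $\lambda_w$ and $\lambda_{w'}$ are positive, so that $w$, $w'$ and $s_{\rr}$ lie in $W_0$. Put $\mathbf{z}=w\y$ and $\h=\x-\mathbf{z}$, and let $\{i,j,k\}=\{1,2,3\}$.

If $\rr=\e_i$, the non-zero coordinates of $\h\times\rr$ are $\pm h_j$ and $\pm h_k$. The matrices $w$ and $w'$ have the same rows $j$ and $k$, so \eqref{edges} proves \eqref{pair}.

Suppose now that $\rr=\e_j-\sigma\e_k$, and set
\[
(a,b,c,d)=(x_j,\sigma x_k,z_j,\sigma z_k),\qquad S=a+b-c-d,\qquad\Sigma=a+b+c+d .
\]
Up to sign, the coordinates of $\h\times\rr$ are $h_i$ and $S$. As $w$ and $w'$ have the same row $i$, we have $v(h_i)\geq\lambda_w+\lambda_{w'}$, and only $S$ remains. Up to sign, $a-c$ and $b-d$ are coordinates of $\h_w$, while $a-d$ and $b-c$ are coordinates of $\h_{w'}$. The quadratic equation in \eqref{system} gives
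\begin{equation}\label{identity}
S\Sigma=-2h_i(x_i+z_i)-\big((a-c)-(b-d)\big)\big((a-d)-(b-c)\big).
\end{equation}

If $\nu=0$, the elements $a,b,c,d$ have the same reduction, which is non-zero because $\bar\x$ has at most one zero coordinate. Then $v(\Sigma)=0$, and \eqref{identity} gives $v(S)\geq\lambda_w+\lambda_{w'}$.

If $\nu>0$, then $i=1$ and exactly one of $w$ and $w'$ lies in $G$. We must therefore show that $v(S)\geq\nu+\lambda_w'+\lambda_{w'}'$. By \eqref{edges},
\[
v(a-c,b-d)\geq\nu+\lambda_w',\qquad v(a-d,b-c)\geq\nu+\lambda_{w'}' .
\]
Since $S=(a-c)+(b-d)=(a-d)+(b-c)$, this suffices if $\lambda_w'$ or $\lambda_{w'}'$ is zero. If both are positive, all differences between $a,b,c,d$ have valuation greater than $\nu=v(a,b,c,d)$, so that $v(\Sigma)=\nu$. Moreover $v(h_1)=v(K)\geq4\nu+\lambda_w'+\lambda_{w'}'$. Hence \eqref{identity} yields $v(S\Sigma)\geq2\nu+\lambda_w'+\lambda_{w'}'$, as required.
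\end{proof}

\begin{lemma}\label{local}
Every non-trivial solution with $v(\x,\y)=0$ satisfies
\[
\sum_{w\in W}\mu_w\geq v(K),\qquad\sum_{w\in W}\sum_{\rr\in R}\big(v(\h_w\times\rr)-\mu_w\big)\geq9v(K).
\]
\end{lemma}

\begin{proof}
All the summands are non-negative, so we may assume that $v(K)>0$. The reduced solution is then trivial. Neither $K$ nor the two sums change when $(\x,\y)$ is replaced by $(w_1\x,w_2\y)$ with $w_1,w_2\in W$, so we may assume the hypotheses of lemma \ref{decomposition}. The first inequality now follows from \eqref{lambda}.

Let $W_0$ be the stabilizer of $\bar\x$ and let $\rho$ be the number of roots orthogonal to $\bar\x$. Each element of $W_0$ has $\rho$ neighbours in $W_0$ and $9-\rho$ outside. According as $\bar\x$ has no, one or two zero coordinates, we have $\rho\leq3$, $\rho\leq2$ or $\rho=4$.

Put $g_w=\mu_w-\lambda_w\geq0$ and recall that $\lambda_w=\mu_w=0$ outside $W_0$. In the double sum we keep only the terms for which $w'=s_{\rr}w$ lies in $W_0$. If $w\notin W_0$, such a term is at least $\mu_{w'}=\lambda_{w'}+g_{w'}$ by \eqref{cross}. If $w\in W_0$, it is at least $\lambda_{w'}-g_w$ by \eqref{pair}. The double sum is thus at least
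\[
9\sum_{w\in W_0}\lambda_w+(9-2\rho)\sum_{w\in W_0}g_w\geq9v(K).\qedhere
\]
\end{proof}

To pass from these valuations to heights, we use integral dependence. This treats all places of $\QQ$ at once, including $2$ and $\infty$.

\begin{lemma}\label{transfer}
Let $\mathbf{f}$ and $\mathbf{g}$ be finite families of forms in $\ZZ[\x,\y]$, all of the same degree. Suppose that $v(\mathbf{g}(\x,\y))\geq v(\mathbf{f}(\x,\y))$ for every valuation $v$ as above and every non-trivial solution with $v(\x,\y)=0$. Then
\[
H(\mathbf{g}(\x,\y))\ll_{\mathbf{f},\mathbf{g}}H(\mathbf{f}(\x,\y))
\]
for all integer solutions of \eqref{system} at which neither vector vanishes.
\end{lemma}

\begin{proof}
By homogeneity, the hypothesis holds without the condition $v(\x,\y)=0$. Let $A$ be the quotient of $\QQ[\x,\y]$ by the two equations \eqref{system}, and let $\mathfrak{a}\subset A$ be the ideal generated by $\mathbf{f}$. The valuative criterion \cite[Theorem 6.8.3]{HS06} states that $g\in A$ is integral over $\mathfrak{a}$ provided that $g\in\mathfrak{a}\mathcal{O}$ for every minimal prime $\mathfrak{p}$ of $A$ and every discrete valuation ring $\mathcal{O}$ between $A/\mathfrak{p}$ and its field of fractions. Such a ring contains $\QQ$. Moreover $\dim A/\mathfrak{p}\geq4$ while the trivial solutions form a set of dimension $3$, so the image of $(\x,\y)$ in $\mathcal{O}$ is a non-trivial solution.

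The criterion therefore applies to each member $g$ of $\mathbf{g}$. Taking the appropriate homogeneous part of an equation of integral dependence, we obtain a relation
\[
g^N+F_1(\mathbf{f})g^{N-1}+\dots+F_N(\mathbf{f})=0
\]
in $A$, where $F_k$ is a form of degree $k$ with rational coefficients. Let $Q$ be a common denominator of all the coefficients arising as $g$ varies. At an integer solution, the relation gives $|g|\ll|\mathbf{f}|$. It also shows that the rational number $Qg/\gcd(\mathbf{f})$ is an algebraic integer, so that $\gcd(\mathbf{f})\leq Q\gcd(\mathbf{g})$. The lemma follows.
\end{proof}

For $\h\in\ZZ^3$ with no zero coordinate, we measure the proximity of $\h$ to the nine roots by
\[
Z(\h)=\prod_{\rr\in R}\frac{H(\h)}{H(\h\times\rr)} .
\]

\begin{lemma}\label{heights}
Every non-trivial integer solution $P=(\x,\y)$ of \eqref{system} satisfies
\[
\prod_{w\in W}H(\h_w)\ll H(P)^{42},\qquad\prod_{w\in W}Z(\h_w)\gg H(P)^{54}.
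\]
\end{lemma}

\begin{proof}
Heights are multiplicative and valuations are additive under tensor products of vectors. By lemma \ref{local}, we can apply lemma \ref{transfer} to the families of degree $48$
\[
\mathbf{f}=K\,P^{\otimes42},\qquad\mathbf{g}=\bigotimes_{w}\h_w,
\]
which gives the first inequality. We can also apply it to the families of degree $486$
\[
\mathbf{f}=K^9\bigotimes_w\h_w^{\otimes9},\qquad\mathbf{g}=P^{\otimes54}\otimes\bigotimes_{w,\rr}(\h_w\times\rr),
\]
which gives the second.
\end{proof}

\section{Calculation of the main term}\label{main term}

Let $N^{\mathrm{sp}}(B)$ be the number of special solutions counted by $N_{2,4}(B)$.

\begin{lemma}\label{special}
There is a real constant $c$ such that, for $B\geq2$,
\[
N^{\mathrm{sp}}(B)=\frac{81\log(4/3)}{\pi^2}B^2\log B+cB^2+O\left(B^{3/2}\log B\right).
\]
\end{lemma}

\begin{proof}
We identify a real triple $(u_1,u_2,u_3)$ of sum zero with $\alpha=u_1-u_2\omega$, and we put $\|\alpha\|=\max|u_i|$. Then $\sum u_i^2=2|\alpha|^2$ and $\sum u_i^4=2|\alpha|^4$. The unit ball of $\|\cdot\|$ is the regular hexagon $\mathcal{H}$ whose vertices are the sixth roots of unity. In particular, this norm is invariant under units and conjugation, and $\|\alpha\|\geq|\alpha|$. Set
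\[
M(B)=\#\{(\alpha,\beta)\in\mathcal{E}^2:\ |\alpha|=|\beta|,\ \|\alpha\|\leq B,\ \|\beta\|\leq B\}.
\]
A positive triple in which one entry is the sum of the other two is the triple of absolute values of exactly two triples of sum zero. By the divisor bound, the pairs $(\alpha,\beta)$ having a zero coordinate contribute $O(B^{1+\varepsilon})$ to $M(B)$. There are $3B^2+O(B)$ values of $\alpha$, and all but $O(B)$ of them give a trivial solution for exactly $12$ values of $\beta$. Hence
\begin{equation}\label{NM}
N^{\mathrm{sp}}(B)=\tfrac14M(B)-9B^2+O(B^{1+\varepsilon}).
\end{equation}

If $|\alpha|=|\beta|$ and $\delta$ is one of the six greatest common divisors of $\alpha$ and $\beta$, then $\alpha=\gamma\delta$ and $\beta=u\bar\gamma\delta$ with $\gamma\in\mathcal{G}$ and $u$ a unit. Every such triple $(\gamma,\delta,u)$ arises in this way, and $\|\beta\|$ does not depend on $u$. Thus
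\[
M(B)=\#\{(\gamma,\delta)\in\mathcal{G}\times\mathcal{E}:\ \Phi(\gamma,\delta)\leq B\},\qquad\Phi(\gamma,\delta)=\max(\|\gamma\delta\|,\|\bar\gamma\delta\|).
\]
The function $\Phi$ is convex in each variable and is at least $|\gamma\delta|$. The function $a(z)=\vol\{\delta\in\mathbb{C}:\Phi(z,\delta)\leq1\}$ is homogeneous of degree $-2$, so there is a constant $I$ such that
\[
\int_{U<|z|\leq U'}a(z)\,\D z=I\log(U'/U).
\]

We write $M(B)=M_1+M_2$, where $M_1$ is the contribution of $|\gamma|\leq B^{1/2}$. For $1\leq U\leq U'\leq2U$, lemma \ref{eisenstein}, applied to two nested convex sets, gives
\begin{align*}
\sum_{\substack{\gamma\in\mathcal{G}\\U<|\gamma|\leq U'}}a(\gamma)
&=\int_{|\delta|\leq1/U}\#\{\gamma\in\mathcal{G}:\ U<|\gamma|\leq U',\ \Phi(\gamma,\delta)\leq1\}\,\D\delta\\
&=\kappa I\log(U'/U)+O\left(U^{-1}\log2U\right).
\end{align*}
The errors are summable over dyadic ranges. The sum of $a(\gamma)$ over $\gamma\in\mathcal{G}$ with $|\gamma|\leq U$ is therefore $\kappa I\log U+c_1+O(U^{-1}\log2U)$ for some constant $c_1$. Counting $\delta$ by lemma \ref{eisenstein}, we find that
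\[
M_1=\sum_{\substack{\gamma\in\mathcal{G}\\|\gamma|\leq B^{1/2}}}\left(B^2a(\gamma)+O\left(\frac B{|\gamma|}\right)\right)=B^2\left(\frac{\kappa I}2\log B+c_1\right)+O\left(B^{3/2}\log B\right).
\]

In $M_2$ we have $|\delta|<B^{1/2}$. For each $\delta$, we count $\gamma$ by lemma \ref{eisenstein}, with an error $O(B|\delta|^{-1}\log B)$, and we substitute $\gamma=Bz$ in the volume. This gives
\[
M_2=\kappa B^2\int_{|z|>B^{-1/2}}b(z)\,\D z+O\left(B^{3/2}\log B\right),
\]
where $b(z)=\#\{\delta\in\mathcal{E}:\Phi(z,\delta)\leq1\}$. We have $b(z)=0$ for $|z|>1$ and $b(z)=a(z)+O(1/|z|)$ for $0<|z|\leq1$. Setting $c_2=\kappa\int_{|z|\leq1}(b(z)-a(z))\D z$, we obtain
\[
M_2=B^2\left(\frac{\kappa I}2\log B+c_2\right)+O\left(B^{3/2}\log B\right).
\]

It remains to evaluate $I$. Let $\mathcal{A}(\varphi)$ be the Euclidean area of $\mathcal{H}\cap e^{i\varphi}\mathcal{H}$, which has period $\pi/3$. For $0<\varphi<\pi/3$, this intersection is a dodecagon circumscribed about the circle of radius $\sqrt3/2$, and the angles between consecutive normals are alternately $\varphi$ and $\pi/3-\varphi$. Hence
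\[
\mathcal{A}(\varphi)=\frac92\left(\tan\frac\varphi2+\tan\left(\frac\pi6-\frac\varphi2\right)\right).
\]
Taking into account the two factors $2/\sqrt3$ in the measures, we get
\[
I=\frac43\int_0^{2\pi}\mathcal{A}(2\theta)\,\D\theta=72\int_0^{\pi/3}\tan\frac\varphi2\,\D\varphi=72\log\frac43 .
\]
Thus $\kappa I/4=81\pi^{-2}\log(4/3)$, and the lemma follows from \eqref{NM}.
\end{proof}

\section{Proof of the main theorems}\label{proof}

\subsection{First steps of the proof}

We begin by discarding the solutions which lie above $\Delta=0$ for at least one of the fibrations.

\begin{lemma}\label{degenerate}
There are $O(B^{1+\varepsilon})$ sporadic integer solutions with $|(\x,\y)|\leq B$ such that $\Delta(\h_w)=0$ for some $w\in W$.
\end{lemma}

\begin{proof}
The set of sporadic solutions is stable under $W\times W$, and $\h_w$ has no zero coordinate. It is therefore enough to treat the two cases
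\[
x_1+x_2+x_3=y_1+y_2+y_3\qquad\text{and}\qquad x_2+x_3=y_2+y_3 .
\]

In the first case, let $\sigma_1,\sigma_2,\sigma_3$ be the elementary symmetric polynomials. By \eqref{system}, each of $\sigma_1$, $\sigma_2$ and $\sigma_2^2-2\sigma_1\sigma_3$ takes the same value at $\x$ and at $\y$. Either $\sigma_1(\x)=0$ and the solution is special, or $\sigma_3(\x)=\sigma_3(\y)$ and $K=0$. So no sporadic solution occurs.

In the second case, put $s=x_2+x_3$, $a=x_2-x_3$ and $b=y_2-y_3$. The system \eqref{system} reads
\[
a^2-b^2=2(y_1^2-x_1^2),\qquad(a^2-b^2)(6s^2+a^2+b^2)=8(y_1^4-x_1^4).
\]
Since $x_1^2\neq y_1^2$, the point $(x_1:y_1:a:b:s)$ lies on the surface $X\subset\mathbb{P}^4$ given by
\[
2x_1^2-2y_1^2+a^2-b^2=0,\qquad4x_1^2+4y_1^2-a^2-b^2-6s^2=0 .
\]
The five columns of coefficients are pairwise non-proportional, so $X$ is a smooth quartic del Pezzo surface. It contains the smooth conic $x_1=y_1$, $a=b$, $4x_1^2=a^2+3s^2$. It also contains the line
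\[
(x_1,y_1,a,b,s)=(q-2p,\ q+2p,\ 2p+2q,\ 2p-2q,\ 2p),
\]
on which $\x=(q-2p,2p+q,-q)$ and $\y=(q+2p,2p-q,q)$ form a trivial solution.

A change of signs of the five coordinates which preserves this line fixes the five distinct points at which a coordinate vanishes. It then acts trivially on the line, and hence on $\mathbb{P}^4$. The images of the line under changes of signs are therefore all the $16$ lines of $X$. These changes of signs are induced by elements of $W\times W$, so all $16$ lines consist of trivial solutions. By lemma \ref{dP4}, the number of remaining integer vectors is $\ll\sum_{d\leq2B}(B/d)^{1+\varepsilon}\ll B^{1+\varepsilon}$.
\end{proof}

Let $E(B)$ be the number of primitive non-trivial solutions with $|(\x,\y)|\leq B$ and $\Delta(\h_w)\neq0$ for all $w\in W$. For a primitive $\h\in\ZZ^3$, let $N(\h,B)$ be the number of primitive solutions with $|(\x,\y)|\leq B$ for which $\x-\y$ is a non-zero multiple of $\h$. We now choose a fibration for each solution.

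\begin{lemma}\label{choice}
There is an absolute constant $c_0>0$ such that
\[
E(B)\leq48\sum_{\h}N(\h,B),
\]
where the sum is over the primitive $\h\in\ZZ^3$ satisfying
\begin{equation}\label{range}
|\h|\leq2B,\qquad\Delta(\h)\neq0,\qquad Z(\h)\geq c_0|\h|^{23/9}B^{-10/9}.
\end{equation}
\end{lemma}

\begin{proof}
For a solution counted by $E(B)$, lemma \ref{heights} gives
\[
\prod_{w\in W}\frac{H(\h_w)^{23/9}}{Z(\h_w)}\ll B^{42\cdot23/9-54}=\left(B^{10/9}\right)^{48}.
\]
One of the $48$ factors is thus $O(B^{10/9})$. For the corresponding $w$, the vector $\h=\h_w/\gcd(\h_w)$ satisfies \eqref{range}, and $(\x,w\y)$ is counted by $N(\h,B)$.
\end{proof}

\subsection{Summation over the fibres}

\begin{lemma}\label{sum fibre}
If $\h$ is primitive, $|\h|\leq2B$ and $\Delta(\h)\neq0$, then
\[
N(\h,B)\ll B^{2/3+\varepsilon}|\h|^{-4/9}.
\]
\end{lemma}

\begin{proof}
Write $\x-\y=\ell\h$ and $\m=\x+\y$. Then $\ell$ is a non-zero integer with $|\ell|\leq2B/|\h|$, and \eqref{fibre} holds. Let $\mathbf{b}_1,\mathbf{b}_2$ be a reduced basis of $\h^\perp$. We have $|\mathbf{b}_1||\mathbf{b}_2|\asymp|\h|$, and $\m=u_1\mathbf{b}_1+u_2\mathbf{b}_2$ with integers $u_i\ll B/|\mathbf{b}_i|$. As $|\mathbf{b}_i|\ll|\h|\ll B$, the triple $(u_1,u_2,\ell)$ lies in a box with $B_1,B_2,B_3\geq1$ and $B_1B_2B_3\ll B^3/|\h|^2$.

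This triple determines the solution. Its greatest common divisor divides $2\x$ and $2\y$, so it is $1$ or $2$. By lemma \ref{smooth}, the triple is a zero of a non-singular cubic form, and lemma \ref{cubics} gives the result.
\end{proof}

\subsection{Summation over the base}

\begin{lemma}\label{sum base}
Let $T\geq1$ and $Y>0$. The number of primitive $\h\in\ZZ^3$ with $|\h|\leq T$, $\Delta(\h)\neq0$ and $Z(\h)\geq Y$ is
\[
\ll T^{\varepsilon}\left(T^{3/2}+\frac{T^3}Y\right).
\]
\end{lemma}

\begin{proof}
For such a vector $\h$ and for $\rr\in R$, put $d_{\rr}=\gcd(\h\times\rr)$. Since $\rr$ has a coordinate equal to $1$ and $\h$ is primitive, we have
\begin{equation}\label{nine}
\h\equiv t_{\rr}\rr\pmod{d_{\rr}}
\end{equation}
for some $t_{\rr}$ coprime to $d_{\rr}$. For distinct roots $\rr$ and $\rr'$, it follows that $\gcd(d_{\rr},d_{\rr'})$ divides the non-zero vector $\rr\times\rr'$, and so is at most $2$. The least common multiple $q$ of the nine integers $d_{\rr}$ thus satisfies $q\gg\prod_{\rr}d_{\rr}$.

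For each prime power exactly dividing $q$, choose a root $\rr$ for which it divides $d_{\rr}$. By the Chinese remainder theorem, the congruences \eqref{nine} imply a single condition
\begin{equation}\label{single}
\h\in\ZZ\h_0+q\ZZ^3,
\end{equation}
where $\h_0\in\ZZ^3$ depends only on the $d_{\rr}$.

Next, let $\rr_0$ be a root minimizing $|\h\times\rr|$. The roots are pairwise non-proportional, so $|\h\times\rr|\gg|\h|$ for the eight others. Hence
\[
Y\leq Z(\h)=\prod_{\rr\in R}\frac{d_{\rr}|\h|}{|\h\times\rr|}\ll\frac{qT}{|\h\times\rr_0|},
\]
and $\h$ lies in the region
\begin{equation}\label{cylinder}
|\h|\leq T,\qquad|\h\times\rr_0|\ll qT/Y .
\end{equation}

Finally, Minkowski's theorem provides a primitive $\n\in\h^\perp$ with $|\n|\ll T^{1/2}$. By \eqref{nine}, we have
\begin{equation}\label{divides}
d_{\rr}\mid\n\cdot\rr\qquad(\rr\in R).
\end{equation}

Let us fix $\n$, $\rr_0$ and the $d_{\rr}$, and count the corresponding $\h$. They lie in the lattice $\Lambda$ of the vectors of $\n^\perp$ satisfying \eqref{single}. Since $\n^\perp\cap q\ZZ^3=q\n^\perp$, the group $\Lambda/q\n^\perp$ embeds in the cyclic group generated by $\h_0$ modulo $q$. The index of $\Lambda$ in $\n^\perp$ is therefore at least $q$, and $\det\Lambda\geq q|\n|$. The plane orthogonal to $\n$ contains a direction orthogonal to $\rr_0$, in which the region \eqref{cylinder} has width $O(qT/Y)$. It thus meets this region in a symmetric convex set of area $O(qT^2/Y)$. By lemma \ref{directions}, the number of $\h$ is
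\begin{equation}\label{per line}
\ll1+\frac{T^2}{Y|\n|}.
\end{equation}

We now sum \eqref{per line} over the data. If $\n\cdot\rr\neq0$ for all roots, then \eqref{divides} leaves $O(T^\varepsilon)$ choices for the $d_{\rr}$. These vectors $\n$ contribute
\[
\ll T^\varepsilon\sum_{\substack{\n\in\ZZ^3\\0<|\n|\ll T^{1/2}}}\left(1+\frac{T^2}{Y|\n|}\right)\ll T^\varepsilon\left(T^{3/2}+\frac{T^3}Y\right).
\]

Suppose instead that $\n\cdot\rr_1=0$ for some root $\rr_1$. This root is unique, for otherwise $\h$ would lie in a plane spanned by two roots and $\Delta(\h)$ would vanish. There are again $O(T^\varepsilon)$ choices for the eight $d_{\rr}$ with $\rr\neq\rr_1$. Moreover $\n=\pm(\h\times\rr_1)/d_{\rr_1}$, so that $d_{\rr_1}\ll T/|\n|$. As $\n$ now runs over a fixed lattice of rank two, the contribution is
\[
\ll T^\varepsilon\sum_{\substack{\n\in\rr_1^\perp\\0<|\n|\ll T^{1/2}}}\frac T{|\n|}\left(1+\frac{T^2}{Y|\n|}\right)\ll T^\varepsilon\left(T^{3/2}+\frac{T^3\log2T}Y\right).
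\]
This proves the lemma.
\end{proof}

\subsection{Conclusion}

We split the sum in lemma \ref{choice} into $O(\log B)$ dyadic ranges $T/2<|\h|\leq T$, where $1\leq T\leq4B$. In each range we apply lemma \ref{sum base} with $Y=c_0(T/2)^{23/9}B^{-10/9}$, together with lemma \ref{sum fibre}. The range contributes
\[
\ll B^{\varepsilon}\left(T^{3/2}+T^{4/9}B^{10/9}\right)B^{2/3}T^{-4/9}\ll B^{31/18+\varepsilon}+B^{16/9+\varepsilon}.
\]
Hence $E(B)\ll B^{16/9+\varepsilon}$. Sorting the solutions by the greatest common divisor of their coordinates and using lemma \ref{degenerate}, we see that the number of sporadic solutions with $|(\x,\y)|\leq B$ is
\[
\ll B^{1+\varepsilon}+\sum_{d\leq B}E(B/d)\ll B^{16/9+\varepsilon}.
\]
This is theorem \ref{sporadic}.

A solution in positive integers is trivial exactly when it is diagonal, so every solution counted by $N_{2,4}(B)$ is either special or sporadic. Theorem \ref{main} therefore follows from theorem \ref{sporadic} and lemma \ref{special}.

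\end{document}
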